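\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsmath,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{question}{Question}
\newtheorem*{mainthm}{Theorem~\ref{t:main}}
\newtheorem*{fillthm}{Theorem~\ref{t:filling}}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Int}{int}

\title{Collapsing products of contractible polyhedra with cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $X\times I^{n-1}$ is collapsible for every contractible compact polyhedron $X$ of
dimension $n\ge 7$. By an example of Berstein, Cohen and Connelly, the exponent cannot be lowered.
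This determines, in these dimensions, the number of factors needed in the higher-dimensional form
of Zeeman's conjecture; the previous upper bound, due to Cohen, was $2n$. We also prove a filling
theorem for null-homotopic curves in arbitrary two-dimensional polyhedra, on which the sharp bound
depends.
\end{abstract}

\maketitle

\section{Introduction}

A collapsible polyhedron is contractible, but the converse fails already in dimension two. Zeeman
noticed that the standard counterexample, the dunce hat, becomes collapsible after multiplication by
an interval, and proposed that this always happens.

\begin{conjecture}[Zeeman~\cite{dunce}]
The product of any contractible compact $2$-polyhedron with $I$ is collapsible.
\end{conjecture}

Dynnikov~\cite{dynnikov} has recently completed the proof that this conjecture is equivalent to the
stable Andrews--Curtis conjecture. In dimensions three and higher its literal analogue is
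false~\cite{cohen77}. On the other hand, Dierker~\cite{dierker} and Lickorish~\cite{lickorish}
showed that every contractible polyhedron becomes collapsible after multiplication by a cube of
large enough dimension; see~\cite{ab} for a version without subdivisions. The higher-dimensional
form of Zeeman's problem is therefore quantitative.

\begin{question}
What is the least $q=q(n)$ such that $X\times I^q$ is collapsible for every contractible compact
polyhedron $X$ of dimension at most $n$?
\end{question}

Two estimates date from the 1970s. The upper one is the following.

\begin{theorem*}[Cohen~\cite{cohen75}]
If $X$ is a contractible compact polyhedron of dimension at most $n$, then $X\times I^{\max(2n,6)}$
is collapsible.
\end{theorem*}

The lower one is due to Berstein, Cohen and Connelly~\cite{bcc} (see also~\cite[Remark~1.13]{mz}),
who found contractible $n$-polyhedra whose product with $I^{n-2}$ is not collapsible. Thus
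$n-1\le q(n)\le 2n$ for $n\ge3$. We know of no later improvement of either bound. We prove that
the lower bound is the true value from dimension seven on.

\begin{mainthm}
Let $X$ be a contractible compact polyhedron of dimension $n$. Then $X\times I^{\max(n-1,6)}$ is
collapsible. Consequently, $q(n)=n-1$ for all $n\ge7$.
\end{mainthm}

For $n=4,5,6$ this lowers Cohen's bounds $8,10,12$ to $6$, but does not determine $q(n)$. For
$n\le 3$ it gives nothing new, and Cohen's theorem for $n=3$ is the base of our induction.

Our construction can be described in terms of Gorelov's theorem~\cite{gorelov} that a collapse is the same thing as a
piecewise-linear free deformation retraction. It implies that the fibres of a collapse are
collapsible, and a generic fibre has a product neighbourhood. We go in the opposite direction: we
first construct such thickened fibres inside $X\times I^q$, and then a retraction along them.
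Removing the fibres opens a free face in every top-dimensional simplex of $X$.

The fibres are made from graphs dual to cochains of $X$, by spanning their cycles much as in the
Whitney trick. The spanning polyhedra may be forced to run through places where $X$ is only
two-dimensional. For $q=n-1$ they must be thickened there in codimension zero, so general position
is of no help. The following result overcomes this.

\begin{fillthm}
Let $A$ be a compact $2$-polyhedron, and let $\gamma\subset A$ be a collared boundary circle that is
null-homotopic in $A$. For every $m\ge3$ there are a collapsible polyhedron $C$, a circle
$\gamma'\subset C$, and an embedding $j\colon C\times I^m\to A\times I^m$ such that
$j^{-1}(\gamma\times I^m)=\gamma'\times I^m$ and $j\colon\gamma'\times I^m\to\gamma\times I^m$ is a
homotopy equivalence.
\end{fillthm}

Two ideas are borrowed. Keeping a cylinder over a chosen subpolyhedron in order to create
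free faces goes back to Dierker and Lickorish. The operation in Lemma~\ref{l:pleat} is the
\emph{special extraction} of Dynnikov~\cite{dynnikov}, who combines it with contractions to bring
contractible $2$-polyhedra to standard form. We follow this strategy, but need a relative version
for polyhedra that are not contractible, and so give full proofs.

\subsection{Notation}

Polyhedra are compact and maps are piecewise linear, except where open subsets are considered. We
write $I=[0,1]$, and $0$ also denotes the origin of a cube. The cone on $G$ with apex $v$ is $v*G$.
A \emph{star with $d$ legs} is a cone on $d$ points. For a manifold $M$, the symbols $\Int M$ and
$\partial M$ denote its interior and boundary.

\section{Preliminaries}

\subsection{Polyhedra and collapsibility}

We refer to~\cite{seminar,rs} for general position, regular neighbourhoods, and the unknotting of
ball pairs in codimension at least three. We also use the \emph{disc theorem}: two equally oriented
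embeddings of a $d$-ball in the interior of a connected oriented $d$-manifold are ambient isotopic.

We write $P\searrow P_0$ if $P$ is reduced to $P_0$ by finitely many steps, each deleting a ball
that meets the rest of the polyhedron in a codimension-zero ball of its boundary. The following
facts are standard.
\begin{enumerate}[nosep]
\item If $P\searrow P_0$, then every triangulation of the pair has a subdivision that collapses
  simplicially, and $P\times Z\searrow P_0\times Z$ for every $Z$.
\item If $P\searrow P_0$ and $P\setminus P_0$ is open in a polyhedron $Y\supset P$, then
  $Y\searrow Y\setminus(P\setminus P_0)$.
\item A collapsible polyhedron of dimension at most two collapses cell by cell to any vertex of any
  of its convex cell decompositions.
\item A cone collapses to any subcone. In particular, $I^q$ collapses to a \emph{bouquet} of any
  number of copies of $I^q$ that meet only in their common corner $0$.
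\end{enumerate}

The next two lemmas are also known; see~\cite{cohen67}.

\begin{lemma}\label{l:trivial}
Let $f\colon E\to I^m$ be a surjection and $E_0\subset E$ a subpolyhedron. There are an $m$-cube
$Q\subset I^m$ and a point $y\in Q$ such that
\[
 (f^{-1}(Q),\,f^{-1}(Q)\cap E_0)\cong(f^{-1}(y),\,f^{-1}(y)\cap E_0)\times Q .
\]
\end{lemma}

\begin{proof}
Make $f$ simplicial, with $E_0$ a subcomplex, and take $Q$ inside an open $m$-simplex. The
intersections of the simplices of $E$ with the preimages of the faces of $Q$ form a convex cell
complex. It is combinatorially isomorphic to $f^{-1}(y)\times Q$.
\end{proof}

The same argument with $m=1$ shows that the frontier of a regular neighbourhood is bicollared,
compatibly with a given subpolyhedron.

\begin{lemma}\label{l:pullback}
Let $\psi\colon\widehat C\to C$ be a surjection with collapsible point inverses, where
$\dim\widehat C\le2$. If $C$ is collapsible, then so is $\widehat C$.
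\end{lemma}

\begin{proof}
Make $\psi$ simplicial onto a collapsible triangulation. The simplices mapped onto a simplex
$\sigma$ correspond, with their face relations, to the cells of the fibre over the barycentre of
$\sigma$. Consider an elementary collapse of $\sigma$ from its free face $\tau$. Collapsing the
fibre over the barycentre of $\sigma$ to a vertex removes all simplices over $\sigma$ except one,
say $s$. Let $t$ be the face of $s$ over $\tau$. In the same way remove all simplices over $\tau$
except $t$, and then collapse $s$ from $t$. After doing this for every elementary collapse of $C$,
we are left with the fibre over a vertex, which is collapsible.
\end{proof}

\subsection{Free deformation retractions and their fibres}

A strong deformation retraction $h_t$ of $P$ onto $P_0$ is \emph{free}~\cite{isbell} if
$h_s\circ h_t=h_{\max(s,t)}$ for all $s,t\in I$.

\begin{theorem*}[Gorelov~\cite{gorelov}]
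$P\searrow P_0$ if and only if there is a piecewise-linear free deformation retraction of $P$ onto
$P_0$.
\end{theorem*}

A subset of $P\times I$ is \emph{downward closed} if, together with $(x,t)$, it contains
$\{x\}\times[0,t]$.

\begin{theorem*}[Cylinderwise collapsing, {\cite[Chapter~7]{seminar}}, {\cite[\S3]{gorelov}}]
If $P\times\{0\}\subset Y_2\subset Y_1\subset P\times I$ are downward closed subpolyhedra, then
$Y_1\searrow Y_2$.
\end{theorem*}

Applying this to one coordinate at a time, we get, for every subpolyhedron $P_0\subset P$,
\begin{equation}\label{e:cube}
 P\times I^l\searrow(P\times\{0\})\cup(P_0\times I^l).
\end{equation}

The following observation shows what one has to construct in order to find a collapse.

\begin{lemma*}
If $h$ is a piecewise-linear free deformation retraction of $P$ onto $P_0$, then every fibre
$h_1^{-1}(y)$, $y\in P_0$, is collapsible.
\end{lemma*}

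\begin{proof}
Since $h_1\circ h_t=h_1$, the homotopy $h$ restricts to a free deformation retraction of the fibre
onto $y$. Apply Gorelov's theorem.
\end{proof}

By the argument of Lemma~\ref{l:trivial}, the fibre over a generic point of a top-dimensional
simplex of $P_0$ is also thickened by a ball. Conversely, a thickened collapsible polyhedron can be
removed by a collapse.

\begin{lemma}\label{l:drill}
Let $D$ be a ball, let $C\times D$ be embedded in $Y$, and let $C\searrow C_0$. If
$(C\setminus C_0)\times\Int D$ is open in $Y$, then $Y$ collapses onto its complement.
\end{lemma}

\begin{proof}
Let $h$ be a free deformation retraction of $C$ onto $C_0$. Choose a collar $\partial D\times I$ in
$D$, and let $\rho\colon D\to I$ be the collar coordinate, extended by $1$. Then
\[
 (c,y,t)\longmapsto\bigl(h_{\min(t,\rho(y))}(c),\,y\bigr)
\]
is a piecewise-linear free deformation retraction of $C\times D$ onto
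$M=\{(c,y)\mid c\in h_{\rho(y)}(C)\}$. Hence $C\times D\searrow M$. The sets $h_t(C)$ decrease with
$t$, so the part of $M$ in $(C\times\partial D)\times I$ is downward closed. The rest of $M$ lies in
$C_0\times D$. Cylinderwise collapsing gives $M\searrow(C\times\partial D)\cup(C_0\times D)$, and
fact~(2) completes the proof.
\end{proof}

\section{Filling curves in two-dimensional polyhedra}

In this section $m\ge3$ is fixed, except in Lemma~\ref{l:straight}.

\begin{definition}
A pair $(A,\gamma)$ is \emph{admissible} if $A$ is a $2$-polyhedron and $\gamma$ is a circle that
is null-homotopic in $A$ and has a neighbourhood $\gamma\times I$ with $\gamma=\gamma\times\{0\}$.

A \emph{filling} of $\gamma$ in $A$ is an embedding $j\colon C\times I^m\to A\times I^m$, with $C$
collapsible, such that $j^{-1}(\gamma\times I^m)=\gamma'\times I^m$ for a circle $\gamma'\subset C$
and $j\colon\gamma'\times I^m\to\gamma\times I^m$ is a homotopy equivalence.
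\end{definition}

Necessarily $\dim C\le2$. Our goal is the following.

\begin{theorem}\label{t:filling}
Every admissible pair has a filling.
\end{theorem}

We first find fillings by discs when $A$ has mild singularities, and then reduce the general case to
this one.

\subsection{Regular discs}

Let $\Sigma\subset A$ be the set of points with no neighbourhood homeomorphic to $\R^2$; it contains
$\gamma$. Call a map $g$ from a surface to $A$ \emph{regular} if it is injective near each point of
$g^{-1}(\Sigma)$. A \emph{regular spanning disc} is a regular map $g$ of a disc $W$ such that
$g^{-1}(\gamma)=\partial W$ and $g\colon\partial W\to\gamma$ is a homeomorphism.

\begin{lemma}\label{l:thicken}
If $\gamma$ has a regular spanning disc, then it has a filling.
\end{lemma}

\begin{proof}
Let $W_1$ be a compact polyhedral neighbourhood of $g^{-1}(\Sigma)$ on which $g$ is locally
injective. By general position in the surface $A\setminus\Sigma$, keeping $g$ fixed on $W_1$, we
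may assume that $g$ is simplicial and injective on each simplex. Choose $f\colon W\to\Int I^m$
linear on simplices and generic on vertices. If $g(w)=g(w')$ with $w\ne w'$, then $f(w)-f(w')$ is a
positive combination of at most three differences of values of $f$ at disjoint pairs of vertices.
These differences are linearly independent because $m\ge3$. So $(g,f)$ embeds $W$ onto a disc
$W'\subset A\times I^m$.

The set of pairs $w\ne w'$ in $W_1$ with $g(w)=g(w')$ is compact. Hence for small $\varepsilon$ the
map $(w,y)\mapsto(g(w),f(w)+y)$ embeds $W_1\times[-\varepsilon,\varepsilon]^m$. Let $U$ be the union
of its image with $A_0\times I^m$, where $A_0\subset A\setminus\Sigma$ is a compact polyhedral
neighbourhood of $g(\overline{W\setminus W_1})$.

Near a point of $W'$ over $\Sigma$, the set $U$ coincides with the embedded product. Near any other
point of $W'$ it is a neighbourhood in $(A\setminus\Sigma)\times I^m$, by the choice of $A_0$ or by
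invariance of domain. Thus, near $W'$, the set $U$ is an $(m+2)$-manifold with boundary
$U\cap(\gamma\times I^m)$, and $W'$ is properly embedded in it. A regular neighbourhood of $W'$ in
$U$ forms with $W'$ a ball pair of codimension $m\ge3$, which is unknotted. The neighbourhood is
therefore homeomorphic to $W\times I^m$, with $\partial W\times I^m$ corresponding to its
intersection with $\gamma\times I^m$. This is a filling.
\end{proof}

Call $A$ \emph{plain} if it contains disjoint circles $S_1,\dots,S_t$ such that
\begin{enumerate}[nosep]
\item a regular neighbourhood $N_i$ of $S_i$ is a bundle over $S_i$ whose fibre is a star with at
  least four legs;
\item the link of every point outside these circles is a graph with all degrees at most three.
\end{enumerate}

\begin{lemma}\label{l:plain}
If $(A,\gamma)$ is admissible and $A$ is plain, then $\gamma$ has a regular spanning disc.
\end{lemma}

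\begin{proof}
Triangulate $A$ finely, with $\gamma$ and the $S_i$ as subcomplexes. Take a van Kampen diagram
$g\colon W\to A$ for $\gamma$ with the least number of $2$-cells~\cite[Chapter~V]{ls}. Since
$\gamma$ is a simple closed curve, $W$ is a disc.

\emph{Step 1: no mirror pairs.} We recall why two $2$-cells with a common vertex $w$ cannot be
mapped onto the same triangle with opposite orientations. Attach an outer collar to $W$, mapped to
$\gamma$, and join the barycentres of the two cells through $w$ by an arc. The boundary of a thin
neighbourhood of this arc is mapped to a loop that is null-homotopic in the complement of the
barycentres of $A$. Redefining $g$ on the neighbourhood removes two preimages of barycentres, and
van Kampen's lemma then gives a smaller diagram.

So the link of each vertex $w$ is mapped to a path in the link $G$ of $g(w)$ that traverses no edge
in both directions. In particular, $g$ is injective near the interior points of edges. The link of
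a vertex of $\gamma$ is an arc, so $g^{-1}(\gamma)=\partial W$ and $g$ is injective near each point
of $\partial W$.

\emph{Step 2: moving branch points into triangles.} Suppose that the closed path $p$ at an interior
vertex $w$ traverses some edge of $G$ twice, necessarily in the same direction. Let $x$ be the
midpoint of that edge. Cutting $p$ at the two passages through $x$ gives closed paths $p'$ and
$p''$, neither of which traverses an edge in both directions. Take the cones on $p'$ and $p''$, slit
each along the outer half of its radius over $x$, and glue the slits crosswise. The result is a disc
with boundary $p$, mapped to the cone on $G$. Use it in place of a small cone neighbourhood of $w$.
This replaces $w$ by two vertices with paths $p'$, $p''$ and creates one branch point. The branch
point lies over the interior of a triangle, and so not over $\Sigma$.

After finitely many such changes, each path traverses each edge at most once. In a graph with
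degrees at most three, such a closed path is embedded. Hence $g$ is now regular, except possibly at
finitely many points over the $S_i$.

\emph{Step 3: the circles.} Fix $i$ and identify $\pi_1(N_i)$ with $\Z$. Each frontier circle $f$ of
$N_i$ winds some number $d_f\ge1$ of times around $S_i$. Let $\Lambda_f\subset d_f\Z$ be the set of
classes of loops in $f$ that bound regular maps of discs into $A\setminus\gamma$. As $f$ misses
$\Sigma$, any map of a surface into $f$ is regular, so $\Lambda_f$ is a subgroup.

Let $f'\ne f$ be another frontier circle, and let $0\ne n\in\Lambda_{f'}\cap d_f\Z$. Pull the bundle
back to the $|n|$-fold cover of $S_i$. A leg ending on $f$ and a leg ending on $f'$ then sweep out
an annulus, which maps to $N_i$ locally injectively and joins loops of class $n$ in $f$ and $f'$.
Thus $n\in\Lambda_f$. The lattice of subgroups of $\Z$ is distributive, so
\begin{equation}\label{e:gcd}
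 \Bigl(\sum_{f'}\Lambda_{f'}\Bigr)\cap d_f\Z=\sum_{f'}(\Lambda_{f'}\cap d_f\Z)=\Lambda_f .
\end{equation}

Choose the $N_i$ disjoint, with frontiers missing the images of the finitely many points where $g$
is not locally injective. The preimage of the frontiers is a family of disjoint circles, which cut
$W$ into planar surfaces. We show by induction, from the innermost circles outwards, that the
restriction of $g$ to each circle $c$ extends to a regular map of a disc missing $\gamma$.

Consider the planar surface whose outer boundary is $c$. Its inner boundary circles bound regular
discs by induction. If the surface is mapped outside the interiors of the $N_i$, then $g$ is regular
on it, and we glue in those discs. If it is mapped into $N_i$, then the class of $c$ in
$\pi_1(N_i)$ is the sum of the classes of the inner circles, and~\eqref{e:gcd} provides the
required disc. Finally, gluing such discs to the outermost surface gives a regular spanning disc.
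\end{proof}

\subsection{Changing the polyhedron}

Below, all polyhedra contain the same collared circle $\gamma$. Write $A\succ A'$ if the existence
of a filling in $A'$ implies the existence of one in $A$.

\begin{lemma}\label{l:transfer}
We have $A\succ A'$ in each of the following cases.
\begin{enumerate}[nosep,label=\textup{(\alph*)}]
\item There is an embedding $A'\times I\to A\times I$ under which the preimage of $\gamma\times I$
  is $\gamma\times I$, and which restricts there to a homotopy equivalence. In particular, this
  holds if $A'\subset A$.
\item There is a surjection $\pi\colon A\to A'$ with collapsible point inverses that is the identity
  over a neighbourhood of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), multiply the embedding by $I^{m-1}$ and compose it with the filling.

For (b), let $j\colon C\times I^m\to A'\times I^m$ be a filling, and let $E\subset A\times I^m$ be
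the preimage of its image under $\pi\times\mathrm{id}$. The map
$j^{-1}\circ(\pi\times\mathrm{id})\colon E\to C\times I^m$ is surjective and has collapsible point
inverses. Apply Lemma~\ref{l:trivial} to its second component, with $E_0=E\cap(\gamma\times I^m)$.
We obtain an embedding $\widehat C\times Q\to A\times I^m$, where $\widehat C$ is the preimage of
some $C\times\{y\}$. Its image meets $\gamma\times I^m$ in $j(\gamma'\times Q)$. Comparing
dimensions gives $\dim\widehat C\le2$, so $\widehat C$ is collapsible by Lemma~\ref{l:pullback}.
\end{proof}

Let $v*G$ be a cone neighbourhood in $A\setminus\gamma$. Suppose $G=G_1\cup G_2$, where
$J=G_1\cap G_2$ is finite and, near each point of $J$, the graph $G$ is an arc with one half in each
$G_i$. Let $T_i\subset G_i$ be a subgraph containing a neighbourhood of $J$ in $G_i$. Take three
disjoint cones
\begin{equation}\label{e:cones}
 a*(G_1\cup T_2),\qquad b*(T_2\cup T_1),\qquad v*(T_1\cup G_2),
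\end{equation}
and glue the first two along $T_2$ and the last two along $T_1$. The copy of $G_1$ in the first cone
and the copy of $G_2$ in the last one form a copy of $G$. Let $A'$ be the result of replacing $v*G$
by this union. The next lemma is a variant of a lemma of Dynnikov~\cite[\S4.2]{dynnikov}, who
treats the case where the $T_i$ are trees.

\begin{lemma}\label{l:pleat}
With this notation, $A\succ A'$.
\end{lemma}

\begin{proof}
We may assume $T_1=G_1$, since in general $A'$ is a subpolyhedron of the one obtained in this case.
Put $H=G_1\cup T_2$. Obtain $G_1'$ from $G_1$ by removing short half-open intervals at the points of
$J$, so that $G_1$ is a regular neighbourhood of $G_1'$ in both $G$ and $H$. Write the neighbourhood
of $v$ as $(v*G)\cup(G\times[0,2])$, and let $V_H=(v*H)\cup(H\times[0,2])$. In $A\times[0,3]$
consider
\begin{align*}
 E&=(A\times[0,1])\cup(V_H\times[0,3]),\\
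 R&=(A\times\{0\})\cup\bigl(G_1'\times\{1\}\times[0,2]\bigr)
    \cup\bigl(((v*G_1')\cup(G_1'\times[0,1]))\times\{2\}\bigr).
\end{align*}
Thus $R$ consists of a floor, a wall over $G_1'$, and a roof joining the top of the wall to the
point $(v,2)$. Let $\widehat A$ be the frontier of a regular neighbourhood of $R$ in $E$. It is
bicollared in $E$, so $A\succ\widehat A$ by Lemma~\ref{l:transfer}(a).

Put $K=(G_1\times\partial I)\cup(J\times I)$. The polyhedron $\widehat A$ consists of three parts.
\begin{enumerate}[nosep]
\item Over the floor there is a copy of $A$ with a hole $G_1\times[1-\varepsilon,1+\varepsilon]$.
  The frontier of the hole is a copy of $K$.
\item Along the wall and the roof, the pair $(E,R)$ is locally the product of $(H,G_1')$ with the
  pair (plane, line). This contributes a tube $K\times I$.
\item The link of $(v,2)$ in $E$ is the suspension $(a*H)\cup(H\times I)\cup(b*H)$. Removing the
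  neighbourhood $G_1\times I$ of the link of $(v,2)$ in $R$ leaves a cap
  $(a*H)\cup(T_2\times I)\cup(b*H)$, attached along $K$.
\end{enumerate}
Project the tube onto $K$, and then project $T_2\times I$ onto $T_2$ and
$G_2\times[1-\varepsilon,1+\varepsilon]$ onto $G_2$. The two cones of the cap and the part of the
floor copy around $v$ become the three cones~\eqref{e:cones}. We obtain a map $\widehat A\to A'$
whose point inverses are points, arcs and squares. By Lemma~\ref{l:transfer}(b),
$\widehat A\succ A'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:filling}]
Choose a finite graph $\Gamma\subset A\setminus\gamma$ without loops that contains
$\Sigma\setminus\gamma$, such that along each open edge $A$ is the product of the edge with a star.
The number of legs is the \emph{degree} of the edge. By the \emph{vertices} of the link $G$ of a
vertex of $\Gamma$ we mean the points corresponding to edges of $\Gamma$. We use three moves, each
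replacing $(A,\gamma)$ by an admissible pair $(A',\gamma)$ with $A\succ A'$.

\emph{Move 0: separating.} Replace each vertex of $\Gamma$ by one vertex for each component of its
link, and keep only the component $A'$ containing $\gamma$. Up to homotopy, $A$ is recovered by
attaching arcs and the discarded components, so $\gamma$ is null-homotopic in $A'$. Let
$\pi\colon A'\to A$ be the natural map, and let $f\colon A'\to\Int I$ separate the points identified
by $\pi$. For small $\varepsilon$, the map $(x,t)\mapsto(\pi(x),f(x)+\varepsilon t)$ is an embedding
as in Lemma~\ref{l:transfer}(a). We perform this move at the start and after each of the other
moves. So all links may be assumed connected.

\emph{Move 1: splitting an edge.} Let $vw$ be an edge of degree $d\ge4$, and let $y$ be the
corresponding vertex of the link $G$ of $v$. Let $G_1=T_1$ be a small star around $y$, with set of
leaves $J$, and let $G_2=\overline{G\setminus G_1}$. In each component of $G_2$ choose a tree whose
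leaves are the points of $J$ in that component. If there is only one such point, take a short arc
starting at it. Let $T_2$ be the union of these trees. The move applies if $T_2$ can be chosen not
to be a star with $d$ legs.

A regular neighbourhood of $vw$ is the union of $v*G$ and a cone $w*(G_1\cup G_2')$, glued along
$G_1$. Apply Lemma~\ref{l:pleat} at $v$. The cones with apexes $v$ and $b$ are now glued along the
star $G_1$. The simplicial map that shrinks the arc $vyb$ to a point sends their union onto a cone
over $G_2\cup T_2$, and its point inverses are points and arcs. Do the same with the cones with
apexes $a$ and $w$, and apply Lemma~\ref{l:transfer}(b). The neighbourhood of $vw$ has been replaced
by
\[
 \bigl(v*(G_2\cup T_2)\bigr)\cup_{T_2}\bigl(w*(T_2\cup G_2')\bigr).
\]
In $\Gamma$, the edge $vw$ is replaced by edges corresponding to the branch points of $T_2$ and to
its leaves outside $J$. All of them have degree less than $d$.

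It remains to check that $\gamma$ is null-homotopic. If we separate $v$, the new neighbourhood
becomes a union of cones, each glued along a tree to the cone with apex $w$. This union is
contractible. So the identity outside the neighbourhood extends to a continuous map $A\to A'$.

\emph{Move 2: splitting a vertex.} Suppose that a link is cut by a two-point set $J$ into connected
graphs $G_1$ and $G_2$, each containing a vertex. Apply Lemma~\ref{l:pleat}, with $T_i\subset G_i$
an arc joining the two points of $J$. The union~\eqref{e:cones} is contractible, so $\gamma$ stays
null-homotopic. The middle cone is a disc, and no new singular edges appear. In $\Gamma$, one vertex
is split into two non-isolated vertices, while the edges and their degrees are unchanged.

Move~1 replaces an edge by edges of smaller degree, and the other moves add no edges. So Move~1 can
be made only finitely often. In between, Move~2 can be made only finitely often, because the number
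of non-isolated vertices is at most twice the number of edges. We may therefore assume that neither
move applies. We claim that $A$ is then plain.

Let $y$ be a vertex of degree $d\ge4$ in a link $G$. As Move~1 does not apply, $T_2$ is a star with
$d$ legs and some centre $y'$. Its legs lie in different components of $G\setminus\{y,y'\}$.
Otherwise some path in $G_2\setminus\{y'\}$ joins two legs and meets $T_2$ only in its ends.
Rerouting one leg along this path would give a tree with leaves $J$ and two branch points.

The degree $d'$ of $y'$ is at least $d$, so the same reasoning applies to $y'$. It gives a vertex
$y''$ of degree at least $d'$ such that the edges at $y'$ lie in different components of
$G\setminus\{y',y''\}$. But $y'$ is joined to $y$ by $d\ge4$ paths with disjoint interiors. This
forces $y''=y$, and hence $d'=d$. Thus $G\setminus\{y,y'\}$ has exactly $d$ components, each attached
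to $y$ by one edge and to $y'$ by one edge. As Move~2 does not apply, none of them contains a
vertex. So $G$ is the suspension of $d$ points.

It follows that the edges of degree at least four form disjoint circles, along which $A$ is locally
the product of an interval and a star. Hence $A$ is plain, and Lemmas~\ref{l:plain}
and~\ref{l:thicken} give a filling.
\end{proof}

\subsection{Straightening the boundary}

We need fillings that are standard along most of $\gamma$. We also record an easy substitute for
Theorem~\ref{t:filling}, valid for every $m$, which uses two extra coordinates.

\begin{lemma}\label{l:straight}
Let $(A,\gamma)$ be admissible, let $e\subset\gamma$ be an arc, and let $F$ be an $m$-cube. Suppose
that $l=2$, or that $l=0$ and $m\ge3$. Then there is a collapsible $2$-polyhedron $C\supset\gamma$
with the following property. For every small enough cube $Q$ concentric with $F$, there is an
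embedding $j\colon C\times Q\to A\times F\times I^l$ such that
\begin{enumerate}[nosep]
\item $j^{-1}(\gamma\times F\times I^l)=\gamma\times Q$, and on this set $j=(\beta,0)$ for an
  embedding $\beta\colon\gamma\times Q\to\gamma\times F$;
\item $\beta$ is the inclusion over a neighbourhood of $\gamma\setminus\Int e$, and maps
  $\Int e\times Q$ into $\Int e\times F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l=2$. Take a null-homotopy $g\colon C\to A$ of $\gamma$, where $C$ is a disc, that maps a
collar of $\partial C$ homeomorphically onto a collar of $\gamma$, and maps the remaining disc $C_0$
to the closure of the complement of that collar. Choose $f\colon C\to I^2$ injective on $C_0$ and
zero on $\partial C$. Put $j(c,x)=(g(c),x,f(c))$.

Let $l=0$. Take a filling $C\times F\to A\times F$, and let $\beta$ be its restriction to
$\gamma'\times F$. Identify $\gamma'$ with $\gamma$ so that $\beta$ is homotopic to the identity.
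After a reflection of $F$ we may assume that $\beta$ preserves orientation. Restrict it to a smaller
concentric cube $Q_0$. Ambient isotopies of $\gamma\times F$ extend to $A\times F$ by means of the
collar, so we may apply them to $\beta$.

Let $e_0\subset\Int e$ be a smaller arc, and let $e_1=\gamma\setminus\Int e_0$. By the disc theorem
we may assume that $\beta$ is the inclusion on the ball $e_1\times Q_0$. Let $x_0$ be the centre of
$F$. The complement of the interior of this ball is a manifold of dimension $m+1\ge4$ with
fundamental group $\Z$. In it, the proper arcs $\beta(e_0\times\{x_0\})$ and $e_0\times\{x_0\}$ are
homotopic with fixed ends, hence ambient isotopic with fixed boundary. So we may assume that they
coincide. Then (2) holds for all small $Q$.
\end{proof}

\section{Collapsing the product}

We now prove the main result. Its inductive step lowers the dimension of $X$ by one.

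\begin{lemma}\label{l:step}
Let $X$ be a simply connected polyhedron of dimension $k+1$ with $H^{k+1}(X;\Z)=0$. Suppose that
$k\ge4$ and $q=k$, or that $k=3$ and $q=5$. Then $X\times I^q\searrow X'\times\{0\}$ for some
subpolyhedron $X'\subset X$ of dimension at most $k$.
\end{lemma}

\begin{proof}
Put $m=k-1$ and $l=q-k$, so that Lemma~\ref{l:straight} applies. We identify $X$ with
$X\times\{0\}$.

\emph{The dual graph.} Triangulate $X$, orient the simplices, and let $b_1,\dots,b_s$ be the
$(k+1)$-simplices. For each $i$ choose a $k$-cochain $u_i$ whose coboundary is $1$ on $b_i$ and $0$
on the others. In the interior of each $k$-simplex $a$ mark $|u_i(a)|$ points. Give them the
orientation of $a$ or the opposite one, according to the sign of $u_i(a)$.

In a $(k+1)$-simplex $b$, call a marked point of $\partial b$ positive if its orientation is the
boundary orientation, and negative otherwise. The signs add up to $\delta u_i(b)$. Join the points in
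pairs of opposite signs by arcs through $\Int b$. One point is left over in $b_i$; join it to a new
point in $\Int b_i$, the \emph{root}. Do this for all $i$, with distinct points and disjoint arcs.
Let $\Delta$ be the union of the components that contain the roots, and let $L$ be the set of
roots. Each component of $\Delta$ contains exactly one root, which has valence one.

Let $D'=[-1,3]^m\times[-1,2]$. Parametrise by $D'$ a small disc around each marked point in its
$k$-simplex, respecting the orientation. The ends of each arc have opposite signs, so these
parametrisations extend over tubes around the arcs. We obtain an embedding $\Delta\times D'\to X$
such that $(\Delta\setminus L)\times\Int D'$ is open in $X$. We write its points as $(\delta,x,r)$,
and call $\Delta\times[0,2]^m\times[0,1]$ the \emph{box}. The box is a regular neighbourhood of a
graph of codimension $k\ge3$. By general position, every loop in its complement is null-homotopic
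in that complement.

\emph{Spanning the cycles.} Choose a maximal forest in $\Delta$. Each edge $e$ outside the forest
forms with it a cycle $\gamma_e$. Let $A_e\subset X$ be the union of the annulus
$\gamma_e\times\{0\}\times[-1,0]$ and the image of a null-homotopy of
$\gamma_e\times\{0\}\times\{-1\}$ that misses the box. Then $A_e$ meets the box only in
$\gamma_e\times\{0\}\times\{0\}$, and forms an admissible pair with this circle. Put
\[
 B_e=A_e\cup\bigl(\gamma_e\times[0,2]^m\times\{0\}\bigr),\qquad F=[1,2]^m,\qquad
 U=[0,2]^m\times I^l .
\]
Lemma~\ref{l:straight} gives embeddings $j_e\colon C_e\times Q\to A_e\times F\times I^l\subset
B_e\times U$, with one cube $Q$ for all $e$, and with boundary maps $\beta_e$. Let
$V_e=\beta_e(\gamma_e\times Q)\subset\gamma_e\times F$.

The boundary of $j_e$ is a copy of $V_e$ whose $F$-coordinate lies in $U$. We turn this coordinate
into $X$. For $x\in F$ and $t\in I$ let $\alpha(x,t)$ have coordinates $\min(x_i-1,t)+t$. They
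increase strictly from $\alpha(x,0)=0$ to $\alpha(x,1)=x$. The maps
\[
 (x,t)\mapsto(\alpha(x,t),x)\qquad\text{and}\qquad(x,t)\mapsto(x,\alpha(x,t))
\]
embed $F\times I$ in $[0,2]^m\times[0,2]^m$, and their images meet only at $t=1$. Together they form
a copy of $F\times I$ running from $\{0\}\times F$ to $F\times\{0\}$. It meets $\{0\}\times[0,2]^m$
only in its first end. Multiply it by $\gamma_e$, regard the first factor $[0,2]^m$ as lying in
$B_e$ and the second as lying in $U$, and restrict to $V_e\times I$. This extends $j_e$ over a
collar attached to $C_e$ along $\gamma_e$.

Keep the name $C_e$ for the enlarged polyhedron, which is still collapsible. We now have a copy
$E_e\subset B_e\times U$ of $C_e\times Q$, in which $\gamma_e\times Q$ is identified by $\beta_e$
with $V_e\times\{0\}\subset X$. Put
\[
 E_e^+=E_e\cup(V_e\times[0,1])\subset X\times U,
\]
where $[0,1]$ is the range of $r$ and the second set lies in $X$. The two sets meet only at $r=0$,
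because $B_e$ misses the part $r>0$ of the box.

\emph{A subpolyhedron of the product.} Collapse $I^q$ to a bouquet of cubes, one for each $e$, and
identify each of them with $U\times I$. Denote the last coordinate by $z$. In the copy of
$X\times U\times I$ corresponding to $e$, put
\[
 Y_e=\bigl(B_e\times U\times[0,\tfrac12]\bigr)\cup\bigl(E_e^+\times I\bigr),
\]
and call the first of these two sets the \emph{base}. The set $Y_e$ is downward closed, and its part
at $z=0$ lies in $X\cup(B_e\times U)$. Cylinderwise collapsing followed by~\eqref{e:cube} gives
\[
 X\times I^q\searrow Y:=X\cup\bigcup_eY_e .
\]

Let $D=Q\times[0,1]$ and $D_0=Q\times\{0\}$. The inclusion over the forest and the maps $\beta_e$
over the other edges define an embedding $\Delta\times Q\to\Delta\times F$. Multiplying by the range
$[0,1]$ of $r$, we get a copy $N$ of $\Delta\times D$ in the box. By
Lemma~\ref{l:straight}(2) and invariance of domain, its subset $(\Delta\setminus L)\times\Int D$ is
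open in $X$.

Identify the square $I^2$ with coordinates $(r,z)$ with a product $I\times[0,1]$ whose two ends are
the disjoint arcs $\{0\}\times[\frac12,1]$ and $[0,1]\times\{0\}$, and whose side $I\times\{0\}$ is
the arc $\{0\}\times[0,\frac12]$. Then $V_e\times I^2$ becomes a product $(\gamma_e\times I)\times D$
joining $E_e\times[\frac12,1]\cong C_e\times D$ to $N$. Let $\Xi$ be obtained from $\Delta$ by
attaching each $C_e$ to $\gamma_e$ through a cylinder $\gamma_e\times I$. We have found an embedding
of $\Xi\times D$ in $Y$ such that
\begin{itemize}[nosep]
\item $Y$ is the union of $X$, the bases, and $\Xi\times D$;
\item $\Xi\times D$ meets $X$ in $N=\Delta\times D$;
\item $\Xi\times D$ meets the bases only in $\Xi\times D_0$, and $(\Xi\setminus\Delta)\times D_0$
  lies in the bases.
\end{itemize}
The polyhedron $\Xi$ is the collapsible fibre announced in the introduction. We now collapse $Y$.

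\begin{description}[leftmargin=0pt,itemsep=4pt]
\item[Claim 1] $Y$ collapses onto $Y_1=Y\setminus\bigl((\Xi\setminus L)\times\Int D\bigr)$.

The removed set is open in $Y$ by the properties just listed. By Lemma~\ref{l:drill} it suffices to
show that $\Xi\searrow L$. For each $e$, collapse the square $e\times I$ of the cylinder from the
edge $e\subset\Delta$. This is possible because $e$ lies on no other chosen cycle. Collapse the rest
of the cylinder onto its two end arcs and one segment joining them. Collapse $C_e$ to an end of this
segment, and then collapse the segment. Only the forest remains, and it collapses to $L$.

\item[Claim 2] $Y_1$ collapses onto a polyhedron $Y_2$ with $\dim(Y_2\cap X)\le k$, by removing only
points of $X$ that lie neither in a set $B_e$ nor in $\Delta\times\partial D$.

Let $R_i=\Int b_i\setminus(N\cup\bigcup_eB_e)$. This open set is connected. Indeed, the complement
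of the box in $\Int b_i$ is connected. From any point of the box outside $N$ and the sets
$\gamma_e\times[0,2]^m\times\{0\}$, one can leave the box by increasing $r$. Finally, the $A_e$ have
codimension at least two in $b_i$.

Triangulate $Y_1$ compatibly with all the sets mentioned. The $(k+1)$-simplices in $b_i$ are
connected to each other through $k$-faces with interiors in $R_i$. Each such face lies in exactly
two larger simplices, because the rest of $Y_1$ meets $X$ only in $N\cup\bigcup_eB_e$. A $k$-simplex
in the disc $\{\text{root}\}\times D$ is a free face of one of these $(k+1)$-simplices. Starting
there, collapse all of them along a maximal tree of the dual graph. Do this for each $i$.

\item[Claim 3] $Y_2$ collapses onto the union of the bases and a subpolyhedron $X'\subset Y_2\cap X$
that contains all the $B_e$.

Let $D_1$ be the $(k-1)$-ball $\overline{\partial D\setminus D_0}$. The part of $Y_2$ outside $X$
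and the bases is $(\Xi\setminus\Delta)\times\Int D_1$. For each $e$, choose a $k$-simplex in
$e\times Q\times\{1\}\subset\Delta\times\partial D$. It is not contained in any $B_{e'}$. The only
$(k+1)$-simplex of $X\cap Y_1$ containing it was removed in Claim~2. So it is a free face of the
$(k+1)$-ball $(e\times I)\times D_1$, and we collapse this ball from it.

The collapses of Claim~1 that follow the removal of the square $e\times I$, up to and including the
collapse of the segment, remove the rest of the cylinder and $C_e$. They remove no point of
$\Delta$. By Lemma~\ref{l:drill}, with $D_1$ in place of $D$, the rest of
$(\Xi\setminus\Delta)\times\Int D_1$ can be collapsed as well.
\end{description}

Finally, each base collapses onto $B_e\subset X'$. Thus $X\times I^q\searrow X'$, and
$\dim X'\le k$.
\end{proof}

\begin{theorem}\label{t:main}
Let $X$ be a contractible compact polyhedron of dimension $n$. Then $X\times I^{\max(n-1,6)}$ is
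collapsible. Consequently, $q(n)=n-1$ for all $n\ge7$.
\end{theorem}

\begin{proof}
Fix $q\ge6$. We show by induction on $n\le q+1$ that $X\times I^q$ is collapsible. For $n\le3$ this
follows from Cohen's theorem.

Let $n\ge4$. After collapsing any superfluous factors $I$, Lemma~\ref{l:step} with $k=n-1$ gives
$X\times I^q\searrow X'\times\{0\}$, where $\dim X'<n$. The polyhedron $X'$ is homotopy equivalent to
$X$, hence contractible. Collapse $I^q$ to a bouquet of two cubes $Q_1$ and $Q_2$.
By~\eqref{e:cube},
\[
 X\times I^q\searrow X\times(Q_1\cup Q_2)\searrow(X\times Q_1)\cup(X'\times Q_2)\searrow X'\times Q_2 .
\]
The last polyhedron is collapsible by the induction hypothesis. This proves the first assertion. The
second follows from it and the lower bound recalled in the next section.
\end{proof}

\section{The lower bound}

The example below and its non-collapsibility are due to Berstein, Cohen and Connelly. We add a short
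homological proof, so that both halves of Theorem~\ref{t:main} can be checked here.

\begin{theorem*}[\cite{bcc}]
For every $n\ge3$ there is a contractible $n$-polyhedron $X$ such that $X\times I^q$ is not
collapsible for $q\le n-2$.
\end{theorem*}

\begin{proof}
Let $M$ be a piecewise-linear homology $n$-sphere with fundamental group $\pi\ne1$. Let $Z$ be an
$(n-1)$-dimensional spine of $M$ with an open ball removed. Then $Z$ is acyclic, so its suspension
$X$ is contractible. For the universal covers we have an exact sequence
\[
 H_n(\widetilde M)\to\Z[\pi]\to H_{n-1}(\widetilde Z).
\]
The first group has rank at most one, so $H_{n-1}(Z;\Z[\pi])=H_{n-1}(\widetilde Z)\ne0$.

Suppose that $P=X\times I^q$ is collapsible and $q\le n-2$. Let $P_0$ be the product of the two
suspension points with $I^q$. Take a collapsible triangulation of $P$ with $P_0$ a subcomplex. The
simplices outside $P_0$, with local coefficients $\Z[\pi]$, form a chain complex that computes the
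locally finite homology of $P\setminus P_0\cong Z\times\R\times I^q$. Its $n$-th homology group is
$H_{n-1}(Z;\Z[\pi])\ne0$.

Consider an elementary collapse of $\sigma$ from $\tau$. If $\dim\tau\ge n-1$, neither simplex lies
in $P_0$, and removing them does not change the homology. If $\dim\tau\le n-2$, the $n$-cycles and
$n$-boundaries are unaffected. So the $n$-th homology group is the same as for a single vertex, that
is, zero. This is a contradiction.
\end{proof}

\section{Discussion}

By Gorelov's theorem, Theorem~\ref{t:main} has a formulation that does not mention triangulations.
For $n\ge7$, the least $q$ for which every contractible $n$-polyhedron times $I^q$ admits a
piecewise-linear free contraction is $n-1$.

The formula $q(n)=n-1$ is trivially true for $n=1$, and for $n=2$ it is Zeeman's conjecture. For
$3\le n\le6$ we have shown only that $n-1\le q(n)\le6$.

\begin{question}
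Is $q(n)=n-1$ for $3\le n\le 6$?
\end{question}

The proof of Theorem~\ref{t:main} gives $q(n)\le\max(n-1,5,q(3))$. Hence any improvement of Cohen's
bound $q(3)\le6$ would settle the case $n=6$. Our argument has two limits in low dimensions. For
$k=3$, the sharp form of Lemma~\ref{l:step} would need fillings with $m=2$, where discs have to be
embedded in four-dimensional manifolds. For $k=2$, the null-homotopies can no longer be pushed off
the dual graph.

It would also be interesting to compute, for an individual contractible polyhedron $X$, the least
$q$ such that $X\times I^q$ is collapsible. The argument of the previous section bounds this number
from below in terms of homology with local coefficients of complements of subpolyhedra. We do not
know to what extent such obstructions determine it.

\begin{thebibliography}{99}

\bibitem{ab} K.~Adiprasito and B.~Benedetti, \emph{Subdivisions, shellability, and collapsibility of
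products}, Combinatorica \textbf{37} (2017), 1--30.

\bibitem{bcc} I.~Berstein, M.~Cohen and R.~Connelly, \emph{Contractible, non-collapsible products
with cubes}, Topology \textbf{17} (1978), 183--187.

\bibitem{cohen67} M.~M.~Cohen, \emph{Simplicial structures and transverse cellularity}, Ann. of
Math. \textbf{85} (1967), 218--245.

\bibitem{cohen75} M.~M.~Cohen, \emph{Dimension estimates in collapsing $X\times I^q$}, Topology
\textbf{14} (1975), 253--256.

\bibitem{cohen77} M.~M.~Cohen, \emph{Whitehead torsion, group extensions, and Zeeman's conjecture in
high dimensions}, Topology \textbf{16} (1977), 79--88.

\bibitem{dierker} P.~Dierker, \emph{Note on collapsing $K\times I$ where $K$ is a contractible
polyhedron}, Proc. Amer. Math. Soc. \textbf{19} (1968), 425--428.

\bibitem{dynnikov} I.~Dynnikov, \emph{On Zeeman's collapsibility conjecture for non-standard
polyhedra}, arXiv:2608.23331.

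\bibitem{gorelov} A.~Gorelov, \emph{Geometry of collapsing and free deformation retraction},
arXiv:2103.16464.

\bibitem{isbell} J.~R.~Isbell, \emph{Six theorems about injective metric spaces}, Comment. Math.
Helv. \textbf{39} (1964), 65--76.

\bibitem{lickorish} W.~B.~R.~Lickorish, \emph{On collapsing $X^2\times I$}, in: Topology of
Manifolds, Markham, Chicago, 1970, 157--160.

\bibitem{ls} R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

\bibitem{mz} S.~A.~Melikhov and J.~Zaj\k{a}c, \emph{Contractible polyhedra in products of trees and
absolute retracts in products of dendrites}, arXiv:1102.0696.

\bibitem{rs} C.~P.~Rourke and B.~J.~Sanderson, \emph{Introduction to Piecewise-Linear Topology},
Springer, 1972.

\bibitem{seminar} E.~C.~Zeeman, \emph{Seminar on Combinatorial Topology}, IH\'ES, 1963.

\bibitem{dunce} E.~C.~Zeeman, \emph{On the dunce hat}, Topology \textbf{2} (1964), 341--358.

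\end{thebibliography}

\end{document}
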